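\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\numberwithin{equation}{section}
\newcommand{\g}{\tilde g}
\newcommand{\eps}{\varepsilon}
\newcommand{\dil}[1]{\langle #1\rangle}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}

\begin{document}
\title[Bias in Gauss sums of higher order]
{Bias in Gauss sums of higher order: below the exponent $5/6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field containing the $n$th roots of unity, and let
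$\g(\varpi)$ be the normalised Gauss sum of order $n$ at a prime $\varpi$ of $F$.
If $n$ does not divide $6$, we prove unconditionally that every smoothly weighted
sum of $\g(\varpi)$ over primes of norm about $X$ is
\[
O\big(X^{5/6-1/(120n)}\big).
\]
The condition on $n$ is necessary. Thus a bias as large as the one that Kummer
observed for cubic Gauss sums occurs only in the orders $2$, $3$ and $6$.

The proof has two main ingredients. The first is a large sieve for Gauss sums in
the level aspect. After amplification it gives Type-I information past the level
$X^{1/3}$ in every order. The second is that the M\"obius function turns a Gauss
sum into another Gauss sum. Our Type-I information therefore detects the parity of
the number of prime factors, and this removes the need for Type-III sums.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Exponential sums over primes}
In 1846 Kummer noticed that the sums $S_p=\sum_{x \bmod p}\exp(2\pi i x^3/p)$,
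for primes $p\equiv1\pmod 3$, tend to be positive. Heath-Brown and Patterson
\cite{HBP} showed that this tendency disappears in the limit. Patterson
\cite{Pat78} explained it by the conjecture
\begin{equation}\label{eq:patterson}
\sum_{\substack{p\le X\\ p\equiv 1\ (3)}}\frac{S_p}{2\sqrt p}\sim
\frac{2(2\pi)^{2/3}}{5\Gamma(\frac23)}\cdot\frac{X^{5/6}}{\log X}.
\end{equation}
Heath-Brown \cite{HB} bounded the left side by $O(X^{5/6+\eps})$. Dunn and
Radziwi\l\l{} \cite{DR} proved a smoothed form of \eqref{eq:patterson} under the
Generalized Riemann Hypothesis, and a recent preprint of OpenAI \cite{OA1} proves
\eqref{eq:patterson} unconditionally.

The same question can be asked for Gauss sums of order $n\ge4$, over a field
containing the $n$th roots of unity. Kubota's theory \cite{Kub} suggests a bias of
size $X^{1/2+1/n}/\log X$, so the cubic bias should exceed that of every higher
order by a power of $X$. Patterson \cite{Pat87} proved equidistribution in every
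order, with the exponent $19/20$ for $n=4$. David, Dunn, Hamieh and Lin
\cite{DDHL} lowered the quartic exponent to $5/6$ over $\mathbb Q(i)$. The function
field problem has been studied by Ma \cite{Ma}, using homological methods.

The exponent $5/6$ is a barrier that does not depend on $n$. It is what the
Cauchy--Schwarz inequality and a perfect large sieve give for products of three
primes of norm $X^{1/3}$. In this paper we pass this barrier in every order in which
it can be passed.

\subsection{Gauss sums over number fields}\label{sec:setup}
Let $m\ge4$ be even, and let $F$ be a number field containing the group $\mu_m$ of
$m$th roots of unity. (If $F\supset\mu_n$ with $n\ge3$, we may take
$m=\operatorname{lcm}(2,n)$.) Let $\prod_v e_v$ be a non-trivial character of
$\mathbb A_F/F$. Fix a finite set $S$ of places containing the infinite places, the
places above $m$, and the finite places at which $e_v$ does not have conductor
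$\mathcal O_v$. We take $S$ so large that the ring $R$ of $S$-integers is a
principal ideal domain. Put
\[
F_S=\prod_{v\in S}F_v,\qquad N(x)=\prod_{v\in S}|x|_v,\qquad
e(x)=\prod_{v\in S}e_v(x).
\]
Then $N(c)=\#(R/cR)$ for $0\ne c\in R$. For $X>0$, let $\dil X\in F_S^\times$ have
component $X^{1/[F:\mathbb Q]}$ at the infinite places and $1$ at the finite ones,
so that $N(\dil X)=X$. A function is called smooth if it is infinitely
differentiable at the infinite places and locally constant at the finite ones.

Let $\xi:\mu_m\to\mathbb C^\times$ be a character of order $n\ge2$. For
$0\neq c\in R$ set $\chi_c(d)=\xi\big((\frac dc)_m\big)$ if $(c,d)=1$, and
$\chi_c(d)=0$ otherwise. The normalised Gauss sums of order $n$ are
\[
\g(k,c)=\frac1{N(c)^{1/2}}\sum_{d \bmod c}\chi_c(d)\,e\Big(\frac{kd}{c}\Big),
\qquad \g(c)=\g(1,c).
\]
We write $\g_\xi$ when several characters are in use.

\begin{theorem}\label{thm:main}
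Suppose that $n\nmid6$, and let $W\in C_c^\infty(F_S^\times)$. Then for $X\ge1$ we
have
\[
\sum_{\varpi}\g(\varpi)\,W\Big(\frac{\varpi}{\dil X}\Big)\ll X^{5/6-1/(120n)},
\]
where $\varpi$ runs through the prime elements of $R$.
\end{theorem}

Since $S$ may be enlarged, the weight $W$ can impose any fixed congruence
condition and carry any fixed Hecke character. The hypothesis on $n$ cannot be
weakened, even for $F=\mathbb Q(\sqrt{-3})$. For $n=2$ the Gauss sum is a locally
constant function of $\varpi\in F_S^\times$. For $n=3$ we have
\eqref{eq:patterson}. For $n=6$, Lemma \ref{le:mobius} shows that a change of $W$
turns the sum into a cubic one.

Theorem \ref{thm:main} also applies to monomial exponential sums and to powers of
Gauss sums. For $k\mid m$ let $\mathcal S_k(\varpi)=\sum_{x\bmod\varpi}e(x^k/\varpi)$.
Note that $\mathcal S_1=0$.

\begin{theorem}\label{thm:cor}
Let $W\in C_c^\infty(F_S^\times)$ and $X\ge1$. For every $k\mid m$ we have
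\[
\sum_\varpi\frac{\mathcal S_k(\varpi)-\mathcal S_{(k,6)}(\varpi)}{N(\varpi)^{1/2}}\,
W\Big(\frac\varpi{\dil X}\Big)\ll X^{5/6-1/(120k)}.
\]
For every $j\ge1$ with $n\nmid6j$ we have
\[
\sum_\varpi\g(\varpi)^j\,W\Big(\frac\varpi{\dil X}\Big)\ll_j X^{5/6-1/(120n)}.
\]
\end{theorem}

\begin{remark}
These results fall short of the expected asymptotic of order
$X^{1/2+1/n}/\log X$, and our saving tends to zero as $n$ grows. Like \cite{DR}, and
unlike \cite{Pat87,DDHL}, we use smooth weights. Moreover, when $p=N(\varpi)$ is
prime, $\g(\varpi)$ differs from the Gauss sum of the corresponding Dirichlet
character by a symbol involving $p/\varpi$. We do not control this symbol, so we
make no claim about $\sum_{x\bmod p}\exp(2\pi ix^n/p)$ for $n\ge5$.
\end{remark}

\subsection{Gauss sums and automorphic forms}
For $r,k\in R$ with $r\neq0$, and for $t\in F_S^\times$, consider the Type-I sums
\[
T_r(k;t)=\sum_{c\equiv0\ (r)}\g(k,c)\,W\Big(\frac ct\Big),\qquad T_r(t)=T_r(1;t).
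\]
In \cite{HB,DR,DDHL} such sums are treated with the functional equation of Kubota's
Dirichlet series. Its conductor grows like $N(r)^{n-2}$, so it loses its force when
$n$ is large. We use instead the following estimate, whose exponents do not depend
on $n$. For squarefree $r$ put $\rho(r)=\prod_{\fp\mid r}(N\fp+1)^{-1}$.

\begin{theorem}\label{thm:level}
Let $W\in C_c^\infty(F_S^\times)$, and let $\Omega\subset F_S$ be compact. Let
$r\in R$ be squarefree, let $t\in F_S^\times$, and suppose that
$1\le K\le X=N(t)$. Then
\begin{equation}\label{eq:level}
\sum_{k\in R\cap\dil K\Omega}\big|T_r(k;t)-\rho(r)T_1(k;t)\big|^2
\ll X^{1+\eps}\Big(1+\frac K{N(r)}\Big).
\end{equation}
We also have $T_1(t)\ll X^{1/2+1/n+\eps}$.
\end{theorem}

This is a metaplectic analogue of the Eisenstein part of the large sieve of
Deshouillers and Iwaniec \cite{DI}. The proof needs no spectral theory. We thicken a
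closed horocycle, as in Bernstein--Reznikov \cite{BR} and Venkatesh \cite{Ven}, and
compute the norm of an incomplete Eisenstein series by unfolding.

The term $k=1$ alone gives an error $X^{1/2+\eps}$ for each $r$. Summed over
$N(r)\le X^{1/3}$, this is again $X^{5/6+\eps}$. However, $T_r(\ell^n;t)$ is close
to $T_r(t)$ for primes $\ell$, so the sum we want occurs about $N(r)^{1/n}$ times
in \eqref{eq:level}. This saves a factor $N(r)^{1/(2n)}$. Amplification by perfect
powers is also used, with $n=6$, in \cite{OA2}.

\subsection{Gauss sums and the M\"obius function}
Classical facts about Jacobi sums show that $\mu(c)\g(c)$ is, up to a smooth factor,
another Gauss sum. The case relating the orders $3$ and $6$ underlies OpenAI's
zero-free half-plane \cite{OA2}, and the idea of absorbing $\mu$ in this way comes
from there. Here we use it in a sieve. It lets us apply the Type-I estimate to the
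moduli with an odd number of prime factors on their own.

\subsection{The overall strategy of the proof}
Take $\gamma$ slightly larger than $1/3$. In Section \ref{sec:II} we save a power
over $X^{5/6}$ in Type-II sums with both variables larger than $X^\gamma$. This rests
on de Faveri's large sieve \cite{dF}. The earlier one of Blomer, Goldmakher and
Louvel \cite{BGL} gives only $X^{5/6+\eps}$. In Sections \ref{sec:level} and
\ref{sec:I} we save a power in Type-I sums up to the level $X^\gamma$.

Harman's sieve then controls the moduli with no prime factor of norm at most
$X^{1-2\gamma}$. These have at most four prime factors. At this point one usually
has to estimate Type-III sums. In \cite{DR} they are shown to be a small multiple of
the main term, without a power saving. We instead restrict to moduli with an odd
number $\omega(c)$ of prime factors. Then $\omega(c)\in\{1,3\}$, and the weight
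$3-\omega(c)$ is supported on the primes. This weight involves only Type-I and
Type-II sums.

\section{Basic facts about $F$}
The field $F$ is totally complex. The ring $R$ is discrete and cocompact in $F_S$,
and is its own annihilator under $(x,y)\mapsto e(xy)$. We give $F_S/R$ volume $1$.
The subgroup $F_S^{\times m}$ of $m$th powers is open and of finite index in
$F_S^\times$, and contains every $\dil X$. By the reciprocity law,
$\chi_a(b)/\chi_b(a)$ depends, for coprime $a$ and $b$, only on their classes modulo
$F_S^{\times m}$.

A change of variable and the Chinese remainder theorem give
\begin{align}
\g(ak,c)&=\overline{\chi_c(a)}\,\g(k,c) &&\text{if }(a,c)=1,\label{eq:g1}\\
\g(k,uc)&=\chi_c(u)\,\g(k,c) &&\text{if }u\in R^\times,\label{eq:g2}\\
\g(k,ab)&=\chi_a(b)\chi_b(a)\,\g(k,a)\g(k,b) &&\text{if }(a,b)=1.\label{eq:g3}
\end{align}
We have $|\g(c)|=\mu^2(c)$. Hence for $k=1$ the identity \eqref{eq:g3} also holds
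when $(a,b)\ne1$, since both sides then vanish.

\begin{lemma}\label{le:mobius}
Let $\xi_2$ be the quadratic character of $\mu_m$, and suppose that $n\ge3$. There
is a smooth function $\eta$ on $F_S^\times$ of modulus $1$, invariant under
multiplication by every $\dil X$, such that
\[
\mu(c)\,\g_\xi(c)=\eta(c)\,\g_{\xi\xi_2}(c)\qquad\text{for all }0\ne c\in R.
\]
\end{lemma}

\begin{proof}
Both sides vanish unless $c$ is squarefree. At a prime $\varpi$ we have
$\g_\xi(\varpi)\g_{\xi_2}(\varpi)=\jmath(\varpi)\g_{\xi\xi_2}(\varpi)$, where
\[
\jmath(\varpi)=N(\varpi)^{-1/2}\sum_{x\bmod\varpi}\chi_\varpi(x)
\Big(\frac{1-x}{\varpi}\Big)_2 .
\]
The factor $\chi_a(b)\chi_b(a)$ in \eqref{eq:g3} is multiplicative in $\xi$. So for
squarefree $c$,
\begin{equation}\label{eq:jacobi}
\mu(c)\,\g_\xi(c)\g_{\xi_2}(c)=\g_{\xi\xi_2}(c)\prod_{(\varpi)\mid c}
\big(-\jmath(\varpi)\big).
\end{equation}
By Weil's theorem \cite{W52} and the Hasse--Davenport relation, $-\jmath$ defines a
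Hecke character of $F$. It is unramified outside $m$, and its infinite components
are powers of $z/|z|$. Thus the product in \eqref{eq:jacobi} equals $\psi(c)$, where
$\psi$ is a character of $F_S^\times$ that is trivial on every $\dil X$.

For squarefree $c$ we also have
$\g_{\xi_2}(c)=N(c)^{-1/2}\sum_{x\bmod c}e(x^2/c)$. This is the inverse of the
product, over $v\notin S$, of the Weil indices of $x\mapsto e_v(x^2/c)$. By the
product formula \cite{W64} it equals the product $\psi_2(c)$ of these indices over
$v\in S$. The function $\psi_2$ has modulus $1$ and factors through
$F_S^\times/F_S^{\times2}$. Take $\eta=\psi/\psi_2$.
\end{proof}

\section{Notational conventions and definitions}
Gothic letters denote non-zero ideals of $R$, and $\fp$ is always prime. Implied
constants may depend on the data of Section \ref{sec:setup}, on $\eps>0$, and on
the test functions and compact sets in use. The value of $\eps$ may change from line
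to line.

A family of test functions is \emph{bounded} if its members are supported in one
compact set, are invariant under one open subgroup at the finite places, and have
uniformly bounded derivatives of each order. All our estimates are uniform over
bounded families.

By the unit theorem there is a compact set $\Omega_0\subset F_S^\times$ such that
every $t\in F_S^\times$ can be moved into $\dil{N(t)}\Omega_0$ by the $m$th power of
a unit. We call $t$ \emph{balanced} if $t\in\dil{N(t)}\Omega_0$, and we fix a
balanced generator of each ideal. By \eqref{eq:g2}, $T_r(k;t)$ does not change when
$t$ is multiplied by the $m$th power of a unit. We may therefore take
$t=\dil{N(t)}$ in any estimate for it, at the cost of letting $W$ vary in a bounded
family. The same applies to the function
\begin{equation}\label{eq:w}
w_t(\fc)=\sum_{cR=\fc}\g(c)\,W\Big(\frac ct\Big).
\end{equation}
It is supported on squarefree ideals with $N\fc\asymp N(t)$, and
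$T_r(t)=\sum_{r\mid\fc}w_t(\fc)$.

\begin{lemma}\label{le:count}
\emph{(i)} If $\Omega\subset F_S$ is compact, then
$\#(rR\cap\dil K\Omega)\ll1+K/N(r)$.

\emph{(ii)} If $V\in C_c^\infty(F_S^\times)$ and $s\in F_S^\times$, then
\[
\sum_{z\in R}V(z/s)=N(s)\int_{F_S}V(x)\,dx+O\big(\min(1,N(s))\big).
\]
\end{lemma}

\begin{proof}
We may assume that $r$ and $s$ are balanced. Elements of $R$ that are bounded at
the finite places of $S$ lie in a fixed lattice of $F\otimes\mathbb R$. After
division by $r$, part (i) counts points of such a lattice in a ball of volume
$O(K/N(r))$. Part (ii) follows from Poisson summation if $N(s)\ge1$. If $N(s)<1$,
the sum is $O(1)$, and it is empty unless $N(s)\gg1$.
\end{proof}

\section{A large sieve in the level aspect}\label{sec:level}
\subsection{The Kubota symbol}
Let $G=\operatorname{SL}_2(F_S)$, and let $\Gamma_0(r)$ be the subgroup of
$\operatorname{SL}_2(R)$ whose lower left entry is divisible by $r$. For squarefree
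$r$ its index is $1/\rho(r)$. Put
$\tau(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\be=(0,1)$.
The map $g\mapsto\be g$ identifies $\tau(F_S)\backslash G$ with a subset of full
measure in $F_S^2$, and we normalise Haar measure on $G$ accordingly.

Suppose that $g\in G$ has bottom row $(c,d)$. Define $\lambda(g)\in F_S^\times$ by
$\lambda(g)_v=c_v$ if $c_v\ne0$, and $\lambda(g)_v=d_v$ otherwise. Let
\[
\sigma(g,h)=\xi\Big(\prod_{v\in S}
\Big(\frac{\lambda(gh)}{\lambda(g)},\frac{\lambda(gh)}{\lambda(h)}\Big)_v\Big),
\]
where $(\cdot,\cdot)_v$ is the Hilbert symbol of order $m$. For
$g\in\operatorname{SL}_2(R)$ put $\kappa(g)=\chi_c(d)$ if $c\ne0$, and $\kappa(g)=1$
if $c=0$. We use Kubota's theorem \cite{Kub}, in the $S$-integral form of \cite{BB}.
With the appropriate one of the two mutually inverse conventions for the Hilbert
symbol, it states that $\sigma$ is a $2$-cocycle on $G$ and that
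\begin{equation}\label{eq:kubota}
\kappa(gh)=\kappa(g)\kappa(h)\sigma(g,h)\qquad
\text{for }g,h\in\operatorname{SL}_2(R).
\end{equation}
Both $\kappa(g)$ and $\sigma(g,h)$ depend on $g$ only through $\bv=\be g$, so we
also write $\kappa(\bv)$ and $\sigma(\bv,h)$. The cocycle relation becomes
\begin{equation}\label{eq:cocycle}
\sigma(\bv,gh)\,\sigma(g,h)=\sigma(\bv,g)\,\sigma(\bv g,h).
\end{equation}
Three further properties follow directly from the definition.
\begin{itemize}
\item[(a)] $\sigma(\bv,h)=1$ if the first coordinates of $\bv$ and $\bv h$ lie in
$F_S^\times$ and their ratio lies in $F_S^{\times m}$.
\item[(b)] $\sigma(z\bv,h)=\sigma(\bv,h)$ for $z\in F_S^{\times m}$.
\item[(c)] $\sigma(\bv,\tau(x)h)=\sigma(\bv\tau(x),h)$ for $x\in F_S$.
\end{itemize}

\subsection{Incomplete Eisenstein series}
Let $f\in C_c^\infty(F_S^\times\times F_S)$ and $Y\ge1$, and put
$\phi(\bv)=f(\bv/\dil Y)$. For squarefree $r$ define the locally finite sum
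\[
E_r(g)=E_r^f(g)=\sum_{\substack{\bv=(c,d)\in R^2\\ cR+dR=R,\ r\mid c}}
\kappa(\bv)\,\sigma(\bv,g)\,\phi(\bv g).
\]
The vectors $\bv$ correspond to the cosets in $\tau(R)\backslash\Gamma_0(r)$. By
\eqref{eq:kubota} and \eqref{eq:cocycle},
\begin{equation}\label{eq:aut}
E_r(hg)=\overline{\kappa(h)\sigma(h,g)}\,E_r(g)\qquad\text{for }h\in\Gamma_0(r).
\end{equation}

\begin{lemma}\label{le:norm}
Uniformly in $r$ we have
\[
\int_{\Gamma_0(r)\backslash G}|E_r-\rho(r)E_1|^2\,dg\ll Y^{2+\eps},\qquad
\int_{\Gamma_0(1)\backslash G}|E_1|^2\,dg\ll Y^{2+2/n+\eps}.
\]
\end{lemma}

\begin{proof}
Let $q\in\{1,r\}$. Unfolding $E_r$ by means of \eqref{eq:aut} gives
\[
\int_{\Gamma_0(r)\backslash G}E_q\overline{E_r}\,dg
=\int_{\tau(F_S)\backslash G}\overline{\phi(\be g)}
\int_{F_S/R}E_q(\tau(x)g)\,dx\,dg=:I(q).
\]
The right side depends only on $q$. Thus the second integral in the lemma is
$I(1)$. Since $\Gamma_0(r)$ has index $1/\rho(r)$, the first is $I(r)-\rho(r)I(1)$.

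Insert the definition of $E_q$ into $I(q)$. The terms with $c=0$ have $\bv=(0,u)$
with $u\in R^\times$. Only $O(1)$ units occur, and they contribute $O(Y^2)$. For
$c\ne0$ we use (c), split $d$ into classes modulo $c$, and unfold the integral over
$x$. We obtain
\[
I(q)=O(Y^2)+\sum_{\substack{c\ne0\\ q\mid c}}\frac{J(c)}{N(c)}
\sum_{d\bmod c}\chi_c(d),
\]
where, for $c\in F_S^\times$,
\[
J(c)=\int_{\tau(F_S)\backslash G}\overline{\phi(\be g)}
\int_{F_S}\sigma\big((c,y),g\big)\,\phi\big((c,y)g\big)\,dy\,dg .
\]
The sum over $d$ equals $\varphi(c)$ if $cR$ is an $n$th power, and vanishes
otherwise. Write such a $c$ as $uz^n$, with $u$ in a fixed set of representatives of
$R^\times/R^{\times n}$. Each $c$ arises from exactly $n$ elements $z$, so
\begin{equation}\label{eq:Iq}
I(q)=O(Y^2)+\frac1n\sum_u\sum_{\substack{0\ne z\in R\\ q\mid z}}
\frac{\varphi(z)}{N(z)}J(uz^n).
\end{equation}

We need three properties of $J$. First, the vectors $(c,y)g$ and $\be g$ have
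determinant $c$. So $J(c)=0$ unless $c/\dil{Y^2}$ lies in a fixed compact subset of
$F_S$. Second, we have $(c,y)g=(c,0)g+y\,\be g$, and the first coordinate of
$\be g/\dil Y$ lies in a fixed compact subset of $F_S^\times$. So $y$ is confined to
a set of measure $O(1)$, and $J(c)\ll Y^2$. These two facts also justify the
unfolding. Third, for $b\in F_S^{\times m}$, the substitution $y\mapsto by$ and (b)
give
\[
J(bc)=N(b)\int_{\tau(F_S)\backslash G}\overline{\phi(\be g)}
\int_{F_S}\sigma\big((c,y),g\big)\,\phi\big(b\cdot(c,y)g\big)\,dy\,dg .
\]
Hence $b\mapsto J(bc)$ is smooth on a fixed neighbourhood of $1$. Its derivatives
there are $O(Y^2)$, and it is invariant under a fixed open subgroup at the finite
places. All of this is uniform in $c$.

Every $z$ that contributes to \eqref{eq:Iq} has $N(z)\ge1$. By the first property
it therefore satisfies $\big|\log|z|_v\big|\ll\log2Y$ for all $v\in S$. A smooth
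partition of unity now expresses $Y^{-2}J(uz^n)$, for $0\ne z\in R$, as a sum of
$O(Y^\eps)$ functions $V(z/s)$. Here $V$ lies in a bounded family,
$N(s)\ll Y^{2/n}$, and the decomposition does not depend on $q$. We use
$\varphi(z)/N(z)=\sum_{\fd\mid z}\mu(\fd)/N\fd$ and Lemma \ref{le:count}(ii) to get
\begin{align*}
\sum_{q\mid z}\frac{\varphi(z)}{N(z)}V\Big(\frac zs\Big)
&=N(s)\int_{F_S}V\cdot\sum_{\fd}\frac{\mu(\fd)}{N\fd\cdot N(\fd\cap qR)}+O(\log2Y)\\
&=\rho(q)\,N(s)\int_{F_S}V\cdot\prod_{\fp}\big(1-N\fp^{-2}\big)+O(\log2Y).
\end{align*}
The main terms cancel in $I(r)-\rho(r)I(1)$, and they contribute
$O(Y^{2+2/n+\eps})$ to $I(1)$.
\end{proof}

\subsection{Restriction to a horocycle}
For $K\ge1$ let $a_K=\operatorname{diag}(\dil{K^{-1/2}},\dil{K^{1/2}})$.

\begin{lemma}\label{le:horo}
Let $E^f$ denote either $E_r^f$ or $E_r^f-\rho(r)E_1^f$. There are finitely many
functions $f_i\in C_c^\infty(F_S^\times\times F_S)$, depending only on $f$, such that
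\[
\int_{F_S/R}|E^f(\tau(x)a_K)|^2\,dx\ll\Big(\frac1K+\frac1{N(r)}\Big)
\sum_i\int_{\Gamma_0(r)\backslash G}|E^{f_i}|^2\,dg .
\]
\end{lemma}

\begin{proof}
Let $U$ be a compact neighbourhood of $1$ in $G$. We take it to be the product of a
ball at the infinite places and a compact open subgroup fixing $f$ at the finite
places. If $U$ is small enough, the second coordinates of $\be U$ lie in
$F_S^\times$, and (a) shows that $\sigma(\bv g,h)=1$ whenever $h\in U$ and $\bv gh$
lies in the support of $\phi$. By \eqref{eq:cocycle}, for $h\in U$ and
$q\in\{1,r\}$,
\[
\sigma(g,h)E_q^f(gh)=\sum_{\bv}\kappa(\bv)\,\sigma(\bv,g)\,\phi(\bv gh).
\]
The right side is smooth in $h$ and independent of the finite components of $h$.
Applying a left invariant differential operator in $h$ replaces $f$ by another test
function. That function does not depend on $Y$, and its support is contained in the
support of $f$. The Sobolev inequality on $U$ therefore gives
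\[
|E^f(g)|^2\ll\sum_i\int_U|E^{f_i}(gh)|^2\,dh .
\]
The function $|E^{f_i}|$ is invariant under $\Gamma_0(r)$ by \eqref{eq:aut}. Hence
\[
\int_{F_S/R}\int_U|E^{f_i}(\tau(x)a_Kh)|^2\,dh\,dx
=\int_{\Gamma_0(r)\backslash G}|E^{f_i}(g)|^2P(g)\,dg,
\]
where
\[
P(g)=\sum_{h\in\tau(R)\backslash\Gamma_0(r)}
\operatorname{meas}\{x\in F_S:\ hg\in\tau(x)a_KU\}.
\]

It remains to show that $P(g)\ll1/K+1/N(r)$. If $x$ and $x'$ belong to the same one
of these sets, then $\tau(\dil K(x-x'))\in UU^{-1}$. So each set has measure
$O(1/K)$. The set is empty unless the bottom row $(c,d)$ of $h$ satisfies
\begin{equation}\label{eq:row}
(c,d)g\in\dil{K^{1/2}}\,\be U .
\end{equation}
If $P(g)\ne0$, we may translate $g$ by $\Gamma_0(r)$ and assume that $(0,1)$
satisfies \eqref{eq:row}. Let $(c,d)$ be any solution. Taking the determinant with
$\be g$ shows that $c/\dil K$ lies in a fixed compact set. By Lemma
\ref{le:count}(i) there are $O(1+K/N(r))$ choices of $c$. If $(c,d)$ and $(c,d')$
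are both solutions, then $(d-d')\be g/\dil{K^{1/2}}$ lies in a fixed compact set,
and hence so does $d-d'$. Thus there are $O(1)$ choices of $d$ for each $c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:level}}
We may assume that $t=\dil X$. Choose $\Phi\in C_c^\infty(F_S)$ with $\Phi\ge0$ and
$\int\Phi=1$. We take its support so small that
$\widehat\Phi(y)=\int\Phi(x)e(-xy)\,dx$ has modulus at least $1/2$ on $\Omega$. Set
\[
f(c,d)=N(c)^{-1/2}\,W(c)\,\Phi(d/c),\qquad Y=XK^{-1/2}.
\]
By (a) we have $\sigma(\bv,\tau(x)a_K)=1$ when $c\ne0$. Therefore
\[
E_r(\tau(x)a_K)=X^{1/2}\sum_{r\mid c}\frac{W(c/\dil X)}{N(c)^{1/2}}
\sum_{d\in R}\chi_c(d)\,\Phi\Big(\dil K\Big(x+\frac dc\Big)\Big).
\]
The $k$th Fourier coefficient of this function of $x\in F_S/R$ is
\[
X^{1/2}K^{-1}\,\widehat\Phi(k/\dil K)\,T_r(k;t).
\]
By Bessel's inequality and Lemmas \ref{le:horo} and \ref{le:norm}, the left side of
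\eqref{eq:level} is
\[
\ll\frac{K^2}X\Big(\frac1K+\frac1{N(r)}\Big)\frac{X^{2+\eps}}K
=X^{1+\eps}\Big(1+\frac K{N(r)}\Big).
\]
The same argument applied to $E_1$, with $K=1$ and $\Omega=\{1\}$, gives
$|T_1(t)|^2\ll X^{1+2/n+\eps}$. \qed

\section{Type-II estimates}\label{sec:II}
From now on we assume that $n\nmid6$. In particular $n\ge4$. Put
\[
\Delta(A,B)=A+B+A^{3/4}B^{1/2}+A^{1/2}B^{3/4}.
\]

\begin{lemma}\label{le:ls}
Let $A,B\ge1$, and let $a$ and $b$ run through the fixed generators of the
squarefree ideals. For all complex numbers $\beta_b$,
\[
\sum_{N(a)\le A}\Big|\sum_{N(b)\le B}\beta_b\,\chi_b(a)^2\Big|^2
\ll(AB)^\eps\Delta(A,B)\sum_b|\beta_b|^2 .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the order of $\xi^2$. Since $n\nmid6$, we have $\nu=2$ or $\nu\ge4$.
The symbol $\chi_b(a)^2$ is the image of $(\frac ab)_\nu$ under an embedding of
$\mu_\nu$ in $\mathbb C^\times$. For the standard family of Hecke characters of order
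$\nu$, with both variables squarefree, the large sieve inequality holds with the
constant $(AB)^\eps$ times
\[
A+B\quad(\nu=2),\qquad\quad
A+B+A^{1-1/\nu}B^{2/\nu}+A^{2/\nu}B^{1-1/\nu}\quad(\nu\ge3).
\]
The first case is due to Goldmakher and Louvel \cite{GL}, and the second to
de~Faveri \cite[Theorem 1.1]{dF}. For $\nu\ge4$ we have
$A(B^2/A)^{1/\nu}\le A+A^{3/4}B^{1/2}$, and the same with $A$ and $B$ exchanged. So
in our cases the constant is $O((AB)^\eps\Delta(A,B))$.

The member of that family indexed by $aR$ is $bR\mapsto(\frac{ua}b)_\nu$ for a unit
$u=u(a)$; see \cite[Section 2.3]{dF}. We split the sum over $a$ according to the
class of $u$ in the finite group $R^\times/R^{\times\nu}$, and absorb
$(\frac ub)_\nu$ into $\beta_b$.
\end{proof}

\begin{prop}\label{prop:II}
Let $N(t)=X=AB$ with $A,B\ge1$, and let $|\alpha_\fa|,|\beta_\fb|\le1$. Then
\[
\sum_{A\le N\fa<2A}\sum_\fb\alpha_\fa\beta_\fb\,w_t(\fa\fb)
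\ll X^{1/2+\eps}\Delta(A,B)^{1/2}.
\]
If $\min(A,B)\ge X^{1/3}$, the right side is $\ll X^{7/8+\eps}\min(A,B)^{-1/8}$.
\end{prop}

\begin{proof}
We may assume that $t=\dil X$ and $N\fb\asymp B$. Let $a$ and $b$ be the balanced
generators of $\fa$ and $\fb$. The generators of $\fa\fb$ that occur in
\eqref{eq:w} are of the form $uab$, with $u$ in a fixed finite set of units. By
\eqref{eq:g2} and \eqref{eq:g3},
\[
\g(uab)=\chi_a(u)\g(a)\cdot\chi_b(u)\g(b)\cdot\chi_a(b)\chi_b(a).
\]
Fix $u$ and the classes of $a$ and $b$ modulo $F_S^{\times m}$. By reciprocity,
$\chi_a(b)\chi_b(a)$ is then a constant multiple of $\chi_b(a)^2$. Fourier inversion
on the group $F_S^\times$ separates $a$ from $b$ in $W(uab/t)$ at a cost $O(1)$. The
resulting coefficients are bounded and supported on squarefree elements. The first
claim now follows from the Cauchy--Schwarz inequality and Lemma \ref{le:ls}.

For the second claim, suppose by symmetry that $X^{1/3}\le B\le A$. Then $A\le B^2$,
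so $\Delta(A,B)\ll A^{3/4}B^{1/2}=X^{3/4}B^{-1/4}$.
\end{proof}

Taking $\beta_\fb=1$ and choosing the phases of $\alpha_\fa$, we see that the same
bounds hold for $\sum_{A\le N(r)<2A}|T_r(t)|$. Here and below, sums over $r$ run
through the fixed generators of the squarefree ideals.

\section{Average Type-I estimates}\label{sec:I}
We begin with the identity behind the amplification.

\begin{lemma}\label{le:hecke}
Let $\ell\nmid r$ be a prime element of $R$, and put $t'=t/\ell^n$. Then
\[
T_r(\ell^n;t)=T_r(t)-T_{r\ell}(t)+N(\ell)^{n/2}
\Big(\Big(1-\frac1{N(\ell)}\Big)T_r(t')+\frac{T_{r\ell}(t')}{N(\ell)}\Big).
\]
\end{lemma}

\begin{proof}
The character $\chi_\ell$ has order exactly $n$. Directly from the definition,
\[
\g(\ell^n,\ell^n)=N(\ell)^{n/2}\Big(1-\frac1{N(\ell)}\Big),\qquad
\g(\ell^n,\ell^{n+1})=N(\ell)^{n/2}\,\g(\ell),
\]
and $\g(\ell^n,\ell^i)=0$ for all other $i\ge1$. If $\ell\nmid b$, then
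\eqref{eq:g1} and \eqref{eq:g3} give
\[
\g(\ell^n,\ell^ib)=\big(\chi_\ell(b)\chi_b(\ell)\big)^i\,\g(\ell^n,\ell^i)\,\g(b).
\]
Write $c=\ell^ib$ in $T_r(\ell^n;t)$. The terms with $i=0$, $n$ and $n+1$
contribute, respectively,
\[
T_r(t)-T_{r\ell}(t),\qquad
\g(\ell^n,\ell^n)\big(T_r(t')-T_{r\ell}(t')\big),\qquad
N(\ell)^{n/2}\,T_{r\ell}(t').
\]
Adding these proves the lemma.
\end{proof}

\begin{prop}\label{prop:I}
Fix $M\ge n$, and put $\gamma=\frac13+\frac1{7M}$ and $\delta=\frac1{56M}$. If
$N(t)=X\ge1$, then
\[
\sum_{N(r)\le X^\gamma}|T_r(t)|\ll X^{5/6-\delta+\eps}.
\]
\end{prop}

\begin{proof}
We may assume that $X$ is large. It suffices to bound
$\Sigma=\sum_{Q\le N(r)<2Q}|T_r(t)|$ for $1\le Q\le X^\gamma$. Since $n\ge4$,
Theorem \ref{thm:level} gives
\begin{equation}\label{eq:pointwise}
T_q(s)\ll N(s)^{1/2+\eps}+N(s)^{3/4+\eps}/N(q)
\end{equation}
for all squarefree $q$ and all $s\in F_S^\times$ with $N(s)\ge1$. Thus
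$\Sigma\ll X^\eps(QX^{1/2}+X^{3/4})$, which is enough if $Q\le X^{1/3-\delta}$.

Now suppose that $X^{1/3-\delta}<Q\le X^\gamma$. Put $L=Q^{1/n}$. Since
$4\le n\le M$, we have
\begin{equation}\label{eq:ranges}
L\ge X^{1/(4M)},\qquad X^{1/3}\le QL\le X^{1/2},\qquad
1\le\min(Q,X/Q^2),\qquad\max(Q,X/Q^2)\le X^{3/8}.
\end{equation}
Let $\mathcal L$ be the set of balanced generators $\ell$ of the prime ideals with
$L\le N(\ell)<2L$. Then $\#\mathcal L\asymp L/\log L$, and an element of norm at
most $X$ is divisible by only $O(1)$ members of $\mathcal L$. For each $r$ we average
Lemma \ref{le:hecke} over those $\ell\in\mathcal L$ that do not divide $r$. This
gives
\[
\Sigma\ll X^\eps(\Sigma_1+\Sigma_2+\Sigma_3+\Sigma_4),
\]
where, with all sums over $Q\le N(r)<2Q$ and $\ell\in\mathcal L$, $\ell\nmid r$,
\begin{align*}
\Sigma_1&=L^{-1}\sum_{r,\ell}|T_r(\ell^n;t)|,&
\Sigma_2&=L^{-1}\sum_{r,\ell}|T_{r\ell}(t)|,\\
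\Sigma_3&=L^{-1}Q^{1/2}\sum_{r,\ell}|T_r(t/\ell^n)|,&
\Sigma_4&=L^{-2}Q^{1/2}\sum_{r,\ell}|T_{r\ell}(t/\ell^n)|.
\end{align*}
Note that $N(t/\ell^n)\asymp X/Q$.

\subsubsection*{The term $\Sigma_1$}
The elements $\ell^n$ are distinct and lie in $\dil Q\Omega$ for a fixed compact set
$\Omega$. Theorem \ref{thm:level} with $K=Q$ and the Cauchy--Schwarz inequality give
\[
\sum_{\ell\in\mathcal L}\big|T_r(\ell^n;t)-\rho(r)T_1(\ell^n;t)\big|
\ll L^{1/2}X^{1/2+\eps}.
\]
Lemma \ref{le:hecke} with $r=1$ and \eqref{eq:pointwise} show that
$T_1(\ell^n;t)\ll X^{3/4+\eps}$. Hence
\[
\Sigma_1\ll X^\eps\big(X^{1/2}QL^{-1/2}+X^{3/4}\big).
\]
Here $QL^{-1/2}\le X^{\gamma(1-1/(2M))}\le X^{1/3-1/(42M)}$.

\subsubsection*{The term $\Sigma_2$}
Each ideal $r\ell R$ arises $O(1)$ times, and its norm lies in $[QL,4QL)$. By
\eqref{eq:ranges}, the second bound in Proposition \ref{prop:II} applies. It gives
\[
\Sigma_2\ll L^{-1}X^{5/6+\eps}\ll X^{5/6-1/(4M)+\eps}.
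\]

\subsubsection*{The terms $\Sigma_3$ and $\Sigma_4$}
For each $\ell$ we apply the first bound in Proposition \ref{prop:II}, with $A=Q$
and $B\asymp X/Q^2$. By \eqref{eq:ranges} we have $\Delta(A,B)\ll X^{15/32}$, so
$\Sigma_3\ll X^{3/4}$. Finally, \eqref{eq:pointwise} gives
$\Sigma_4\ll X^\eps(X^{1/2}QL^{-1}+X^{3/4})$, which is smaller than our bound for
$\Sigma_1$.

All four terms are $O(X^{5/6-\delta+\eps})$.
\end{proof}

\section{Combinatorial decompositions}
The first step in the next proof is the fundamental lemma of Harman's sieve
\cite[Chapter~3]{Har}. The second step uses the parity information in hypothesis
(I).

\begin{lemma}\label{le:sieve}
Fix $C\ge1$ and $\frac13<\gamma<\frac25$. Let $X$ be large, and put $H=X^\gamma$.
Let $w$ be a function supported on squarefree ideals with norm in $[X/C,CX]$.
Suppose that
\begin{align}
\sum_{N\fr\le H}\Big(\Big|\sum_{\fr\mid\fc}w(\fc)\Big|
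+\Big|\sum_{\fr\mid\fc}\mu(\fc)w(\fc)\Big|\Big)&\le\mathcal E,\tag{I}\\
\Big|\sum_{H<N\fa\le X/H}\sum_\fb\alpha_\fa\beta_\fb\,w(\fa\fb)\Big|&\le\mathcal E
\qquad\text{whenever }|\alpha_\fa|,|\beta_\fb|\le1.\tag{II}
\end{align}
Then $\sum_\fp w(\fp)\ll\mathcal E\log X$.
\end{lemma}

\begin{proof}
Let $w^-=\frac12(1-\mu)w$. This is the restriction of $w$ to ideals with an odd
number of prime factors, and it satisfies (I). It also satisfies (II), because
$\mu(\fa\fb)=\mu(\fa)\mu(\fb)$ when $\fa\fb$ is squarefree. Put $Z=X/H^2$, and call
an ideal \emph{rough} if it has no prime factor of norm at most $Z$.

\subsubsection*{Step 1}
Let $|\theta_\fr|\le1$ be supported on rough ideals of norm at most $H$. We claim
that
\begin{equation}\label{eq:fund}
\sum_\fr\theta_\fr\sum_{\substack{\fr\mid\fc\\ \fc\text{ rough}}}w^-(\fc)
\ll\mathcal E\log X.
\end{equation}
List the primes of norm at most $Z$ as $\fp_1,\dots,\fp_D$. For an ideal $\fa$, let
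$\iota(\fa)$ be the largest $i$ with $\fp_i\mid\fa$, or $0$ if there is none. By
M\"obius inversion, the left side of \eqref{eq:fund} equals
\[
\sum_\fr\sum_{\fd\mid\fp_1\cdots\fp_D}\theta_\fr\,\mu(\fd)
\sum_{\fr\fd\mid\fc}w^-(\fc).
\]
The product $\fr\fd$ determines both $\fr$ and $\fd$. So by (I), the terms with
$N(\fr\fd)\le H$ contribute at most $\mathcal E$.

In each remaining term, order the prime factors of $\fd$ by increasing index. Write
$\fd=\fd_1\fd_2$, where $\fd_1$ is the shortest initial segment with
$N(\fr\fd_1)>H$. Put $\fa=\fr\fd_1$ and $\fc=\fa\fb$. Then $H<N\fa\le HZ=X/H$, and
$\fa$ determines $\fr$ and $\fd_1$. For given $\fa$ and $\fb$, the ideal $\fd_2$
runs through the divisors of $\fb$ composed of primes $\fp_i$ with $i>\iota(\fa)$.
The sum of $\mu(\fd_2)$ is $1$ if $\iota(\fb)\le\iota(\fa)$, and $0$ otherwise. It
therefore equals
\[
\int_0^1\exp\big(2\pi iy(\iota(\fa)-\iota(\fb))\big)
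\sum_{h=0}^D\exp(-2\pi ihy)\,dy .
\]
The sum over $h$ has $L^1$ norm $O(\log X)$. Applying (II) for each $y$ proves
\eqref{eq:fund}.

\subsubsection*{Step 2}
Since $\gamma<2/5$ and $X$ is large, we have $Z^5>CX$ and $CX/Z^2\le X/H<X/C$. So a
rough ideal $\fc$ in the support of $w^-$ has either one or three prime factors. In
the first case its prime factor has norm greater than $X/H$. In the second case all
three have norm at most $X/H$. Hence
\[
3\sum_\fp w(\fp)=\sum_{\fc\text{ rough}}w^-(\fc)\Big(3
-\sum_{\substack{\fp\mid\fc\\ N\fp\le H}}1
-\sum_{\substack{\fp\mid\fc\\ H<N\fp\le X/H}}1\Big).
\]
The first two terms in the bracket are handled by \eqref{eq:fund}, and the third by
(II).
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:cor}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $X$ is large. Let $w=w_{\dil X}$, so that the sum to be
estimated is $\sum_\fp w(\fp)$. Take $M=2n$ in Proposition \ref{prop:I}. Then
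\[
\gamma=\frac13+\frac1{14n}<\frac25,\qquad\delta=\frac1{112n}.
\]
We check the hypotheses of Lemma \ref{le:sieve} with
$\mathcal E\ll X^{5/6-\delta+\eps}$.

After a dyadic decomposition, Proposition \ref{prop:II} bounds the sum in (II) by
$X^{7/8-\gamma/8+\eps}=X^{5/6-\delta+\eps}$. Proposition \ref{prop:I} bounds the
first half of (I). For the second half, Lemma \ref{le:mobius} gives
\[
\mu(\fc)w(\fc)=\sum_{cR=\fc}\g_{\xi\xi_2}(c)\,(\eta W)\Big(\frac c{\dil X}\Big).
\]
The character $\xi\xi_2$ has order at most $2n=M$. Its order does not divide $6$,
because $(\xi\xi_2)^6=\xi^6\ne1$. So Proposition \ref{prop:I} also applies to
$\xi\xi_2$ and $\eta W$.

Lemma \ref{le:sieve} now gives $\sum_\fp w(\fp)\ll X^{5/6-1/(112n)+\eps}$, and the
theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cor}]
Detecting $k$th powers modulo $\varpi$ with characters gives
\[
N(\varpi)^{-1/2}\mathcal S_k(\varpi)=\sum_{\xi^k=1,\ \xi\ne1}\g_\xi(\varpi).
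\]
Subtracting $\mathcal S_{(k,6)}$ removes exactly the characters with $\xi^6=1$. Each
remaining character has order at most $k$, and Theorem \ref{thm:main} applies to it.

For the second assertion, note that $\xi^j\ne1$. Therefore
\[
\g_\xi(\varpi)^j=\g_{\xi^j}(\varpi)\cdot N(\varpi)^{-(j-1)/2}
\sum_{x_1+\dots+x_j\equiv1\ (\varpi)}\chi_\varpi(x_1\cdots x_j).
\]
As in Lemma \ref{le:mobius}, Weil's theorem shows that the last factor equals
$(-1)^{j-1}\psi(\varpi)$, where $\psi$ is a character of $F_S^\times$ that is trivial
on every $\dil X$. The order of $\xi^j$ is at most $n$ and does not divide $6$. We
conclude by applying Theorem \ref{thm:main} to $\xi^j$ and $\psi W$.
\end{proof}

\end{document}
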